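\documentclass[12pt]{iopart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\be}[1]{\begin{equation}\label{#1}}
\newcommand{\ee}{\end{equation}}
\newcommand{\eqref}[1]{(\ref{#1})}
\newcommand{\tfrac}[2]{{\textstyle\frac{#1}{#2}}}
\newcommand{\ia}[1]{\int_{-a}^a{#1}\;dX}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sW}{\mathsf W}
\newcommand{\sh}{\mathsf h}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[Self-similar asymptotics of thin films]{Thin films become self-similar up to the no-slip exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} Droplets governed by the thin film equation $h_t+(h^n\,h_{xxx})_x=0$ are expected to spread like the source-type self-similar solution, which exists if and only if $0<n<3$. For $n=1$ this is a theorem of Carrillo and Toscani. We prove it for every $n\in(1,3)$, and in particular in the whole weak slippage range $2<n<3$, for all strong solutions with compactly supported initial data. No smallness, symmetry or connectedness is assumed. We obtain an algebraic rate in $\mathrm L^1\cap\mathrm H^1$, the exact spreading law of the contact lines, and the uniqueness of the solution issued from a Dirac mass. The proof attaches two lengths to a film, which coincide only on self-similar profiles, and shows that a gap between them decreases. This monotonicity comes from a new sharp inequality of Bernis type, for which the source-type profile is optimal.
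\end{abstract}

\pacs{Primary: 02.30.Jr; 02.30.Sa. Secondary: 47.15.gm; 68.15.+e}

\bigskip{\small \noindent\emph{Keywords:} thin film equation; weak slippage; source-type solutions; intermediate asymptotics; Bernis inequalities; best matching profiles; delay}\bigskip

In 1992, F.~Bernis, L.A.~Peletier and S.M.~Williams described in \cite{BPW} the self-similar spreading of a point mass under the thin film equation
\be{TFE}
h_t+\big(h^n\,h_{xxx}\big)_x=0\quad(t,x)\in\R^+\times\R\;.
\ee
For any $n\in(0,3)$ and $M>0$, there is a unique even function $H\in C^1(\R)$ of mass $M$ which is positive on some interval $(-a,a)$, vanishes elsewhere, and solves
\be{Profile}
H^{n-1}\,H'''=X\quad X\in(-a,a)\;.
\ee
It generates the \emph{source-type solution}
\[
h_\infty(t,x)=\frac1{R(t)}\,H\!\left(\frac x{R(t)}\right)\quad\mbox{with}\quad R(t)=\big((n+4)\,t\big)^\frac1{n+4}\,.
\]
No such solution exists if $n\ge3$. It is commonly conjectured that $h_\infty$ attracts all droplets of mass $M$, as Barenblatt solutions do for second order diffusions. However, \eqref{TFE} has no comparison principle, and when $n\neq1$ the profile is not explicit and the usual relative entropies are no longer adapted to the equation.

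In this paper we prove the conjecture for $1<n<3$. We call a nonnegative function $h\in C^1(\R)\cap\mathrm H^1(\R)$ \emph{admissible} if it is smooth on $\{h>0\}$ and has finite \emph{dissipation}
\[
\cD:=\int_{\{h>0\}}h^n\,h_{xxx}^2\;dx\;.
\]
The $C^1$ regularity means that the contact angle is zero. A \emph{strong solution} of mass $M$ is a continuous function $h\ge0$ on $(0,\infty)\times\R$, smooth on $\{h>0\}$, such that $h(t,\cdot)$ has mass $M$ for all $t$ and is admissible for almost all $t$, $h\in\mathrm L^\infty_{\rm loc}((0,\infty);\mathrm H^1(\R))$, $\cD\in\mathrm L^1_{\rm loc}(0,\infty)$, and $h_t+J_x=0$ in the sense of distributions with $J:=h^n\,h_{xxx}\,\mathbf 1_{\{h>0\}}$. Such solutions are provided by the standard existence theory \cite{BF,BBD,BP}; see \cite{B1,B2} for their finite speed of propagation and \cite{DG} for measures as initial data. Our result applies to any of them, however it has been constructed.

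\begin{theorem}\label{Thm:Main} Let $n\in(1,3)$ and $M>0$. There are constants $C>0$ and $\gamma\in(0,1)$, depending only on $n$ and $M$, with the following property. Let $h$ be a strong solution of mass $M$ whose support stays in a bounded set for $0<t\le1$. Assume that $h(t,\cdot)$ converges weakly, as $t\to0$, to a measure supported in an interval of length $L>0$. Then, for some $x_0\in\R$,
\be{Rate}
\hspace*{-1.5cm}\big\|R(t)\,h\big(t,x_0+R(t)\,\cdot\big)-H\big\|_{\mathrm L^1\cap\mathrm H^1}\le C\left(\frac L{R(t)}\right)^\gamma\quad\mbox{if}\quad R(t)\ge C\,L\;.
\ee
As $t\to+\infty$, the set $\{h(t,\cdot)>0\}$ lies between two intervals centered at $x_0$, both of half-length $a\,R(t)+O\big(R(t)^{1-\gamma/13}\big)$. If the initial measure is $M\,\delta_0$, then $h=h_\infty$.\end{theorem}

The mechanism can be described as follows. The scaling $h\mapsto\lambda^{4/n}\,h(t,x/\lambda)$ preserves both \eqref{TFE} and \eqref{Profile}, so we fix $M$ once and for all by the condition $\frac32\ia{H'^2}=1$. Let $y=\int_{-a}^XH$ be the mass variable and define $\sW$ on $[0,M]$ by
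\[
\sW(y)=W(X):=\tfrac12\,H'^2-H\,H''\,.
\]
To a function $h\ge0$ of mass $M$, with $F(x):=\int_{-\infty}^xh$, we associate
\[
\hspace*{-1.5cm}\cE:=\frac32\int_\R h_x^2\;dx\;,\quad\cN:=\int_\R\sW(F)\;dx\;,\quad\cA:=\int_{\{h>0\}}\sW'(F)^2\,h^n\;dx\;.
\]
The quantities $\cD$, $\cE$, $\cN$ and $\cA$ are equal to $1$ if $h=H$. They are translation invariant, and $h\mapsto\lambda^{-1}\,h(\cdot/\lambda)$ multiplies them respectively by $\lambda^{-n-7}$, $\lambda^{-3}$, $\lambda$ and $\lambda^{1-n}$. Hence $\ell:=\cE^{-1/3}$ and $\cN$ are two measures of the length of the film.

\begin{theorem}\label{Thm:Ineq} There is a numerical constant $\eps_0>0$ such that, if $n\in(1,3)$ and $\eps=\eps_0\,\min\{n-1,3-n\}$, any admissible function of mass $M$ with $\cN<\infty$ satisfies
\be{Main}
\cE\,\cN^3\ge1\quad\mbox{and}\quad\cD\,\cN^2\ge\cA\,\cE^2\,\big(\cE\,\cN^3\big)^\eps\,.
\ee
\end{theorem}
Along the flow we have $\cE'=-\,3\,\cD$ and $\cN'\le\sqrt{\cA\,\cD}$. This has two consequences:
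\begin{enumerate}
\item The length $\ell$ lags behind $\cN$, and the gap $\cN^\theta-\ell^\theta$, with $\theta=3\,\eps/2$, is nonincreasing. Since $\ell$ diverges, $\cN/\ell$ tends to $1$, which forces the film to take the shape of $H$.
\item If the initial datum is a Dirac mass, the gap vanishes initially and therefore at all times, which gives uniqueness.
\end{enumerate}
The exponent $\gamma=\eps/8$ that we obtain is small and not expected to be optimal. The method gives no result for $0<n<1$, nor in higher dimensions.

\medskip Earlier convergence results deal with $n=1$, for which $H$ is a polynomial \cite{SH}. J.A.~Carrillo and G.~Toscani proved convergence in $\mathrm L^1$ in \cite{CT02}, using the relative entropy of a porous medium equation with the same profile. Convergence in $\mathrm H^1$ is due to E.~Carlen and S.~Ulusoy \cite{CU}, and the multidimensional case to D.~Matthes, R.~McCann and G.~Savar\'e \cite{MMS}. Still for $n=1$, finer asymptotics can be found in \cite{G,S,SW} and uniqueness for a Dirac mass in \cite{MMT}. For other exponents, linear stability has been studied in \cite{BW}, the singularity of $H$ at the contact line in \cite{GGO}, and perturbations of travelling waves in \cite{GW}. For general solutions, the known bounds on the support have the right power of $t$ but not the right constant \cite{B1,HS}. We refer to \cite{GI} for a recent review.

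Several ideas are borrowed from these and other works. Comparing a solution with a \emph{best matching} profile, and reading the monotonicity of a scale as a delay, is the approach of J.~Dolbeault and G.~Toscani to fast diffusion \cite{DT}, which is our starting point; see also \cite{CT14} for scale invariant entropies. The weight $W$ appears in the Hessian of the energy in mass coordinates, as in \cite{GI}. Testing $h_{xxx}$ against $h_x^3$ is the method of F.~Bernis \cite{B3}. What is new here is the length $\cN$, the sharp form of Bernis' inequality, and Theorem~\ref{Thm:Ineq}.

Equation \eqref{TFE} describes a viscous film driven by surface tension, and $n$ encodes the boundary condition on the substrate \cite{ODB}. The value $n=1$ corresponds to a Hele-Shaw cell, $n=2$ to Navier slip and $n=3$ to the no-slip condition. In the weak slippage range $2<n<3$, the entropy of \cite{BF} is infinite for a droplet. Our proof relies only on the balance of mass and energy, which is why it goes all the way to $n=3$.

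\section{The source-type profile and the mass variable}\label{Sec1}

In the rest of the paper $n\in(1,3)$, and $C$ denotes positive constants which depend only on $n$ unless otherwise specified.

\subsection{Properties of the profile}

Along with $W$, we consider on $(-a,a)$ the functions
\[
\Phi:=\tfrac12\,H'^2\,,\quad\nu:=X^2\,H^{2-n}\,,\quad V:=\frac{|X|}{|H'|}\,H^{3-n}\,,\quad\Gamma:=-\,H\,H'\,.
\]
By \eqref{Profile}, they satisfy
\be{Id}
\hspace*{-2cm}W'=-X\,H^{2-n}\,,\quad(X\,W)'=W-\nu\;,\quad\Gamma'=W-3\,\Phi\;,\quad\frac{H''}{H'}=\frac W\Gamma+\frac{H'}{2\,H}\;.
\ee
On $[0,a]$, the function $H'$ is strictly convex and vanishes at both ends. Hence $H'<0$ and $X/|H'|$ is increasing on $(0,a)$, and $H''$ is integrable. The monotone function $W$ has a limit at $a$. This limit is zero, since otherwise $|H''|$ would be larger than a multiple of $1/H$, hence of $1/(a-X)$, near $a$. Therefore $W>0$ on $(-a,a)$, which means that $\sqrt H$ is concave there, and \eqref{Id} gives
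\[
\ia W=\ia\nu=3\ia\Phi=1\;.
\]
Since $\sW'=-X\,H^{1-n}$ is decreasing, $\sW$ is concave.

We claim that, on $(0,a)$,
\be{Three}
3\,H''\le X\,H'''\,,\quad V\le(3-n)\,W\,,\quad\Gamma\le X\,W\,.
\ee
The first inequality follows from $X\,H''\le X\,H''-H'=\int_0^X\xi^2\,H^{1-n}\,d\xi\le\frac13\,X^3\,H^{1-n}$. The second one follows from
\[
W(X)=\int_X^a\xi\,H^{2-n}\,d\xi\ge\frac X{|H'(X)|}\int_X^aH^{2-n}\,|H'|\,d\xi=\frac{V(X)}{3-n}\;.
\]
For the third one, note that $K:=X\,W-\Gamma$ vanishes at $0$ and at $a$, and that
\[
K'=3\,\Phi-\nu\;,\quad\Big(\log\frac\Phi\nu\Big)'=\frac{2\,K}{X\,\Gamma}-(n-1)\,\frac{|H'|}H
\]
by \eqref{Id}. At a negative minimum of $K$ we would have $3\,\Phi=\nu$ and $K''=\nu\,(\log(\Phi/\nu))'<0$, which is impossible.

An even function $\varphi$ of $X$ can be seen as a function $\hat\varphi$ of the height $\eta\in(0,H(0)]$, defined by $\hat\varphi(H(X))=\varphi(X)$. We have $\hat\Phi(0)=\hat W(0)=0$, $\hat\Phi'(H)=H''$ and
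\be{Hat}
\hat\Phi-\eta\,\hat\Phi'=\hat W\,,\quad\eta\,\hat W'=-\,\eta^2\,\hat\Phi''=\hat V\,.
\ee
The function $\eta^{n-1}\,\hat\Phi''=-|X|/|H'|$ is negative and increasing in $\eta$. Hence $\hat\Phi$ is concave, $\eta\,\hat\Phi'''\ge(n-1)\,|\hat\Phi''|$, and
\be{Wsecond}
\hat W''=-\,\hat\Phi''-\eta\,\hat\Phi'''\le(2-n)\,|\hat\Phi''|\;.
\ee

\subsection{Comparison of the two lengths}

Let $h\in\mathrm H^1(\R)$ be nonnegative, of mass $M$. We define a continuous function $\sh$ on $[0,M]$ by $\sh(F(x))=h(x)$, and regard functions of $y$ as functions of $X$ through $dy=H\,dX$. The ratio
\[
g:=\sh/H
\]
compares the two heights at the same mass, and it is positive almost everywhere. On $\{h>0\}$ we have $dx=dX/g$, so that
\be{AN}
\cA=\ia{\nu\,g^{n-1}}\;,\quad\cN=\ia{\frac Wg}+\int_{\{h=0\}}\sW(F)\;dx\;.
\ee
Moreover $\sh^{3/2}\in\mathrm H^1_0(0,M)$ and $\cE=\frac23\int_0^M|(\sh^{3/2})_y|^2\,dy$. If $\psi$ has compact support in $(-a,a)$, an integration by parts based on $\Gamma'=W-3\,\Phi$ shows that
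\[
\frac23\int_0^M\big|(H^{3/2}\,\psi)_y\big|^2\,dy=\ia{\Big(W\,\psi^2+\tfrac23\,H^2\,\psi'^2\Big)}\;.
\]
We apply this with $H^{3/2}\,\psi=(\sh^{3/2}-\delta)_+$ and let $\delta\to0$. If $\cN$ is finite, we can assume by a dilation that $\cN=1$. Then $f:=\cE\,\cN^3-1$ is equal to $\cE+3\,\cN-4$, and we find that
\be{Deficit}
\hspace*{-2cm}f\ge\ia{\Big[W\Big(g^3+\frac3g-4\Big)+\frac23\,H^2\,\big|(g^{3/2})'\big|^2\Big]}+3\int_{\{h=0\}}\sW(F)\;dx\ge0\;.
\ee
This is the first inequality in \eqref{Main}. The deficit $f$ will play the role of a relative entropy.

\section{A sharp inequality of Bernis type}\label{Sec2}

In this section $h$ is an admissible function such that $\max h\le H(0)$. Its mass is arbitrary. We now compare the two slopes at the same height, by setting
\[
s:=\frac{|h_x|}{\sqrt{2\,\hat\Phi(h)}}\quad\mbox{if}\quad h_x\neq0\;,\qquad s:=0\quad\mbox{otherwise}\;.
\]

\subsection{The height as a variable}

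Let $I$ be a connected component of $\{h_x\neq0\}$. On $I$ we have $0<h<H(0)$ and, up to a reflection, $h_x<0$. In this section only, $X$ is related to $x$ by $h(x)=H(X)$. It ranges over an interval $(X_1,X_2)\subset(0,a)$, and $dX=s\,dx$. With primes denoting derivatives in $X$, we have
\[
w:=\tfrac12\,h_x^2-h\,h_{xx}=W\,s^2+\Gamma\,s\,s'\quad\mbox{and}\quad w_x=-\,h\,h_{xxx}\;.
\]
We claim that
\be{Bernis}
\int_Ih^n\,h_{xxx}^2\;dx=\int_{X_1}^{X_2}H^{n-2}\,s\,w'^2\;dX\ge\int_{X_1}^{X_2}Q\;dX
\ee
where
\[
Q:=\tfrac15\,(\nu+2\,W+6\,\Phi)\,s^5+6\,X\,\Gamma\,s^3\,s'^2\,.
\]
There is equality if $h=H$.

Consider first a compact subinterval of $(0,a)$ on which $s^2$ is smooth, positive inside and zero at both ends. Expanding $H^{n-2}\,s\,(w'+X\,H^{2-n}\,s^2)^2\ge0$, we get
\[
H^{n-2}\,s\,w'^2\ge-\,2\,X\,s^3\,w'-\nu\,s^5\,.
\]
Two integrations by parts and \eqref{Id} give
\begin{eqnarray*}
\hspace*{-1cm}-\int X\,s^3\,w'\,dX&=&\int\Big[W\,s^5+\tfrac15\,(3\,X\,W+\Gamma)\,(s^5)'+3\,X\,\Gamma\,s^3\,s'^2\Big]\,dX\\
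&=&\int\Big[\tfrac15\,(W+3\,\nu+3\,\Phi)\,s^5+3\,X\,\Gamma\,s^3\,s'^2\Big]\,dX\;,
\end{eqnarray*}
which proves the inequality on such an interval.

In the general case, let $s_\delta^2:=(s^2-\delta/H'^2)_+$ for $\delta>0$. Since $h_x$ is continuous and square integrable, each component of $I\cap\{h_x^2>\delta\}$ is relatively compact in $I$. This is where the zero contact angle is used. On such a component, $W\,s_\delta^2+\Gamma\,s_\delta\,s_\delta'=w-\delta/2$ has the same derivative as $w$, and $s_\delta\le s$. We apply the above computation to $s_\delta$, sum over the components, and obtain \eqref{Bernis} by Fatou's lemma as $\delta\to0$.

\subsection{An improved estimate involving the energy}

We shall use the term in $s'^2$ to control $\cE$. Assume that $\eps_0\le1/80$ and let
\[
\alpha:=1+\tfrac52\,\eps\;,\quad\beta:=1-\tfrac{11}2\,\eps\;,\quad p:=2+\eps=\tfrac12\,(3\,\alpha+\beta)\;.
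\]
Then
\be{Param}
\alpha\le\tfrac{25}{24}\;,\quad\beta\ge\tfrac9{10}\,\alpha\;,\quad\beta\ge(2-n)\,\alpha\;.
\ee
We introduce the weights
\[
\hspace*{-1.5cm}\Psi:=\alpha\,W+\beta\,\Phi\;,\quad\omega:=\tfrac15\,\big(\nu+(2-\alpha)\,(W-\Phi)\big)=\tfrac15\,H\,j\;,
\]
where $j:=X\,H'''-(2-\alpha)\,H''$. By \eqref{Three}, we have $j\ge\frac23\,X\,H'''$. As $H''(0)=-W(0)/H(0)<0$, the functions $j$ and $\omega$ are positive. The integrals of $\Psi$ and $\omega$ over $(-a,a)$ are respectively
\[
q:=\tfrac23\,p\quad\mbox{and}\quad r:=1-\tfrac13\,p\;,
\]
and we define
\[
\cB:=\frac1r\int_{\{h_x\neq0\}}\hat\omega(h)\,s^6\;dx\;,\quad\cZ:=\frac1q\int_\R\hat\Psi(h)\;dx\;.
\]
Both are equal to $1$ if $h=H$, and \eqref{Bernis} already shows that $r\,\cB\le\cD$.

Let $G(s):=\frac65\,\alpha\,(2\,s^2-s^4)$ if $s\le1$ and $G(s):=\frac65\,\alpha$ if $s\ge1$. By Young's inequality, \eqref{Id} and $\Gamma\le X\,W$, we have
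\[
\hspace*{-1.5cm}6\,X\,\Gamma\,s^3\,s'^2\ge\Gamma\,G_s\,s'-\frac{\Gamma\,G_s^2}{24\,X\,s^3}\ge(\Gamma\,G)'+(3\,\Phi-W)\,G-\frac{W\,G_s^2}{24\,s^3}\;.
\]
As a consequence,
\be{Pointwise}
s\,\big(Q-(\Gamma\,G)'\big)\ge\omega\,s^6+3\,p\,\Phi\,s^2-\Psi+W\,P_1(s)+\Phi\,P_2(s)
\ee
where, since $8-\alpha=3\,p+\beta$,
\[
\hspace*{-1.5cm}P_1=\frac\alpha5\,s^6+\alpha-s\,G-\frac{G_s^2}{24\,s^2}\;,\quad P_2=\frac{3\,p+\beta}5\,s^6-3\,p\,s^2+3\,s\,G+\beta\;.
\]
These two functions are nonnegative. For $s\ge1$ this can be read on
\[
\hspace*{-2cm}P_1=\tfrac\alpha5\,(s^6-6\,s+5)\;,\quad P_2=\tfrac{9\,\alpha}{10}\,s\,(s^5-5\,s+4)+\tfrac\beta2\,(s^2-1)^2\,(s^2+2)\;.
\]
For $s\le1$, we have $G_s^2/(24\,s^2)=\frac{24}{25}\,\alpha^2\,(1-s^2)^2\le\alpha\,(1-s^2)^2$ by \eqref{Param}, and
\begin{eqnarray*}
&&P_1\ge\tfrac\alpha5\,s^2\,(1-s)^2\,(s^2+8\,s+10)\;,\\
&&P_2=\tfrac12\,(1-s)^2\,\Big[\beta\,(1+s)^2\,(2+s^2)-\tfrac95\,\alpha\,s^2\,(5+2\,s-s^2)\Big]\;.
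\end{eqnarray*}
The last bracket is at least $12\,s^2\,(\beta-\frac9{10}\,\alpha)\ge0$, because $(1+s)^2\ge4\,s$, $2+s^2\ge3\,s$ and $5+2\,s-s^2\le6$.

The function $\Gamma\,G(s)$ tends to $0$ at $X_1$ and at $X_2$. Indeed $G$ is bounded, $\Gamma$ vanishes at $0$ and at $a$, and $s$ tends to $0$ at any other end point. We integrate \eqref{Pointwise} with respect to $dx=dX/s$, recall that $3\,\Phi\,s^2=\frac32\,h_x^2$, and sum over all components $I$ to get
\[
\cD+q\,\cZ\ge r\,\cB+p\,\cE\,.
\]
Assume that $0<\cZ<\infty$. Applied to $h(\lambda\,\cdot)$, this inequality reads $\cD\ge r\,\cB+p\,\lambda^{-4}\,\cE-q\,\lambda^{-6}\,\cZ$. With $\lambda^2=\cZ/\cE$, we end up with
\be{Step1}
\cD\ge r\,\cB+(1-r)\,\cE^3\,\cZ^{-2}\ge\cB^r\,\cE^p\,\cZ^{-q}\,.
\ee

\section{Dissipation and the two lengths}\label{Sec3}

This section completes the proof of Theorem~\ref{Thm:Ineq}. Let $h$ be admissible, of mass $M$. By a dilation which preserves the mass, we can assume that
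\[
\max h=H(0)\;.
\]
Let $k:=\alpha+\beta=2-3\,\eps$. According to \eqref{Step1}, it is enough to prove that
\be{Goal}
\cB^r\ge\cA\,\cZ^q\,\cN^{-k}\,.
\ee
We come back to the mass variable and to the function $g$ of Section~\ref{Sec1}.

\subsection{A Hardy inequality}

Let $m:=9-\frac32\,(n-1)$. We claim that
\be{Hardy}
r\,m\,(\cB-1)\ge\ia{\big(\alpha\,V+(n-1)\,\nu\big)\,(g^m-1)}\;.
\ee
Define $z$ on $[0,H(0)]$ by $z(H(X))=\int_{|X|}^aj^{1/6}\,H\,d\xi$, and let $z_*:=z(H(0))$, $u:=z(\sh)$ and $u_0:=z(H)$. The function $u$ is continuous with values in $[0,z_*]$, and $|u_y|^6=\hat\jmath(h)\,s^6$ wherever $0<u<z_*$. Hence $u\in\mathrm W^{1,6}_0(0,M)$ and
\[
5\,r\,\cB=\int_0^Mu_y^6\;dy=\ia{H^{-5}\,u'^6}\;.
\]
Up to a reflection, $u$ takes the value $z_*$ at some $X_*\in[0,a)$. On $(0,a)$, \eqref{Profile} gives
\be{jprime}
j'=X\,H'''\,\Big(\frac\alpha X+(n-1)\,\frac{|H'|}H\Big)>0\;.
\ee

Let $\mu:=j^{5/6}$, $v_-:=\int_{-a}^Xj^{1/6}\,H\,d\xi$ and $v_+:=2\,z_*-v_-$, so that $u_0=\min\{v_-,v_+\}$. Young's inequality provides Picone's inequality (see \cite{AH}) in the form
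\[
H^{-5}\,u'^6\ge\mp\,\mu\,\big(u^6/v_\pm^5\big)'\,.
\]
We use it with $v_-$ on $(-a,X_*)$ and with $v_+$ on $(X_*,a)$, and integrate by parts. There is no contribution from $-a$: for $X<0$, \eqref{jprime} implies $v_-\ge j^{1/6}\,y$, hence $\mu\,u^6/v_-^5\le u^6/y^5\le\int_0^yu_y^6\,dy$. The same holds at $a$. With $\varphi:=v_-^{-5}+v_+^{-5}$, which is increasing on $[0,a)$, we obtain
\begin{eqnarray*}
5\,r\,\cB&\ge&\ia{|\mu'|\,\frac{u^6}{u_0^5}}+z_*^6\,\mu(X_*)\,\varphi(X_*)-\int_0^{X_*}\mu'\,u^6\,\varphi\;dX\\
&\ge&\ia{|\mu'|\,\frac{u^6}{u_0^5}}+z_*^6\,\mu(0)\,\varphi(0)\;.
\end{eqnarray*}
All these inequalities are equalities if $u=u_0$. By subtraction,
\be{Picone}
5\,r\,(\cB-1)\ge\ia{|\mu'|\,\frac{u^6-u_0^6}{u_0^5}}\;.
\ee

Next we check that $z^6$ is a convex function of $\eta^m$. At $\eta=H(X)$ with $X>0$, the sixth power of $\eta^{1-m/6}\,z'(\eta)$ is $j\,H^{12-m}/H'^6$. By \eqref{Id}, \eqref{Three}, \eqref{jprime} and $j\ge\frac23\,X\,H'''$, its logarithmic derivative in $X$ is
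\[
\frac{j'}j-(9-m)\,\frac{|H'|}H-6\,\frac W\Gamma\le\frac{3\,\alpha}{2\,X}-\frac6X<0\;.
\]
Thus $\eta^{1-m/6}\,z'$ is increasing in $\eta$, and so is $\eta^{-m/6}\,z$ because $z(0)=0$. It follows that $\eta^{1-m}\,z^5\,z'$ is increasing, which is the announced convexity. It implies that
\[
u^6-u_0^6\ge\tfrac6m\,u_0^5\,H\,z'(H)\,(g^m-1)\;.
\]
Since $6\,|\mu'|\,H\,z'(H)=5\,\big(\alpha\,V+(n-1)\,\nu\big)$ by \eqref{jprime}, \eqref{Hardy} follows from \eqref{Picone}.

Note that we have not used the finiteness of $\cN$. As $r\,\cB\le\cD$ and $m>n-1$, we deduce from \eqref{Hardy} and from the scaling properties that any admissible function of mass $M$ satisfies
\be{Abound}
\cA\le C\,(1+\cD)\;,
\ee
where $C$ also depends on positive upper and lower bounds for $\max h$.

\subsection{Reduction to one real variable}

By \eqref{Wsecond} and \eqref{Param}, $\hat\Psi$ is concave, and \eqref{Hat} gives $\hat\Psi-\eta\,\hat\Psi'=k\,\hat W-\alpha\,\hat V$. In $q\,\cZ=\ia{\hat\Psi(g\,H)/g}$ we bound $\hat\Psi$ by its tangent at $H$ and get
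\be{Zbound}
q\,(\cZ-1)\le k\,(\cN-1)-\alpha\ia{V\Big(\frac1g-1\Big)}\;.
\ee
In particular $\cZ$ is finite. In the same way, $0\le\hat\Phi(g\,H)/g\le W/g+\Phi-W$, so that
\be{Nbound}
\cN\ge\tfrac23\;.
\ee

Let $\bar n:=3-n$, so that $m=6+\frac32\,\bar n$ and, by \eqref{Three}, $\ia V\le\bar n<2$. The number $v:=\ia{V\log g}$ is finite by \eqref{AN} and \eqref{Hardy}, and we set $\tau:=e^{-v/2}$. We complete the measure $V\,dX$ by an atom on which $g=1$, so as to reach the total mass $\bar n$ or $2$. Jensen's inequality then shows that
\[
\hspace*{-2cm}\ia{V\,(g^m-1)}\ge\bar n\,\big(e^{m\,v/\bar n}-1\big)\;,\quad\ia{V\Big(\frac1g-1\Big)}\ge2\,(\tau-1)\;.
\]
It also shows that $\ia{\nu\,g^m}\ge\cA^{m/(n-1)}$. Let
\[
S:=r\,m-(n-1)=\tfrac32\,\bar n-\tfrac13\,\eps\,m\quad\mbox{and}\quad\vartheta:=\alpha\,\bar n/S\;.
\]
Since $\eps\le\eps_0\,\bar n$, we have $0<\vartheta<1$ and $\vartheta=\frac23+O(\eps_0)$, uniformly in $n$. Inequality \eqref{Hardy} yields
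\[
r\,m\,\cB\ge S\,\big(1-\vartheta+\vartheta\,e^{m\,v/\bar n}\big)+(n-1)\,\cA^\frac m{n-1}\,.
\]
We use the arithmetic-geometric inequality, and then the monotonicity of power means together with $m/\bar n\ge9/2$, to find that
\be{Bbound}
\frac{\cB^r}\cA\ge\big(1-\vartheta+\vartheta\,e^{m\,v/\bar n}\big)^{\frac\alpha\vartheta\,\frac{\bar n}m}\ge\big(1-\vartheta+\vartheta\,\tau^{-9}\big)^\frac{2\,\alpha}{9\,\vartheta}\,.
\ee
On the other hand, since $k-q=\frac23\,\beta$, \eqref{Zbound} implies that
\[
0<q\,\cZ\le k\,\cN-(k-q)\,Y\quad\mbox{with}\quad Y:=1+\frac{3\,\alpha}\beta\,(\tau-1)\;.
\]
The derivative of $N\mapsto(k\,N-(k-q)\,Y)^q\,N^{-k}$ has the sign of $Y-N$. In view of \eqref{Nbound}, the worst value of $\cN$ is therefore $N_*:=\max\{Y,\frac23\}$. Altogether, \eqref{Goal} holds provided that the function
\[
\hspace*{-1.5cm}\Lambda(\tau):=\frac{2\,\alpha}{9\,\vartheta}\,\log\big(1-\vartheta+\vartheta\,\tau^{-9}\big)+k\,\log N_*-q\,\log\frac{k\,N_*-(k-q)\,Y}q
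\]
is nonnegative on $(0,\infty)$. This function depends only on the parameters $\eps$ and $\vartheta$.

\subsection{An elementary inequality}

Consider first the limit case $(\eps,\vartheta)=(0,\frac23)$, in which $Y=3\,\tau-2$. If $\tau=\frac89\,(1-\delta)$ with $0\le\delta<1$, then $N_*=\frac23$ and $\Lambda$ has the sign of $1+2\,\tau^{-9}-\frac{27}4\,(1+2\,\delta)^4$. Since $2\,(9/8)^9>5.77$ and $(1-\delta)^{-9}\ge1+9\,\delta+45\,\delta^2+165\,\delta^3+495\,\delta^4$, this quantity is larger than
\[
0.02-2.07\,\delta+97.65\,\delta^2\,,
\]
which has a negative discriminant. Hence $\Lambda>0$ on $(0,\frac89]$. If $\tau\ge\frac89$, then $N_*=Y$ and $\Lambda$ has the sign of
\[
\hspace*{-1.5cm}(\tau^9+2)\,(3\,\tau-2)^2-3\,\tau^9=9\,\tau^{11}-12\,\tau^{10}+\tau^9+18\,\tau^2-24\,\tau+8\;.
\]
By Descartes' rule of signs, this polynomial has at most four positive roots, counted with multiplicity. It is positive at $0$, negative at $\frac23$ and positive at $\frac89$, and it vanishes at $1$ together with its derivative. This accounts for all four roots. We conclude that $\Lambda(\tau)>0$ if $\tau\neq1$, and that $\Lambda''(1)>0$.

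For all $(\eps,\vartheta)$ close to $(0,\frac23)$, we still have $\Lambda(1)=0$ and $\Lambda'(1)=-\,2\,\alpha+2\,\alpha=0$. The function $\Lambda$ is continuous in $(\tau,\eps,\vartheta)$ and smooth near $\tau=1$. It tends to $+\infty$ as $\tau\to0$ and as $\tau\to+\infty$, uniformly in $(\eps,\vartheta)$. Hence $\Lambda\ge0$ for all $(\eps,\vartheta)$ in a neighbourhood of $(0,\frac23)$. This determines $\eps_0$ and completes the proof of Theorem~\ref{Thm:Ineq}.

\section{Thin films become self-similar}\label{Sec4}

We now consider a solution $h$ as in Theorem~\ref{Thm:Main}. By dominated convergence, $\cN$ has a limit as $t\to0$, which is at most $L_0:=W(0)\,L$.

\subsection{A monotone gap}

Let us first justify the evolution of $\cE$ and $\cN$. We use the classical inequality of Bernis \cite{B2,B3}: if $\frac12<n<3$, $h$ is admissible and $\zeta\ge0$ is Lipschitz with compact support, then
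\be{Classical}
\hspace*{-2.3cm}\int_{\{h>0\}}\zeta^6\,\big(h^{n-4}\,h_x^6+h^{n-1}\,|h_{xx}|^3\big)\,dx\le C\int_{\{h>0\}}\big(\zeta^6\,h^n\,h_{xxx}^2+\zeta_x^6\,h^{n+2}\big)\,dx\;.
\ee
It extends to bounded Lipschitz functions $\zeta$ by truncation.

By Scheff\'e's lemma, $t\mapsto h(t,\cdot)$ is continuous in $\mathrm L^1(\R)$, hence in $C_0(\R)$ by interpolation. The sets $\{h\ge\delta\}$ are thus compact in $[t_1,t_2]\times\R$ for $0<t_1<t_2$. Let $c_\delta:=c(\cdot/\delta)$, where $c$ is smooth, nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. If $\phi(x)$ is bounded in $C^2$, we can differentiate $\frac12\int\phi\,c_\delta(h)\,h_x^2\,dx$ using \eqref{TFE} in the classical sense. The result is $-\int c_\delta(h)\,J\,(\phi\,h_x)_{xx}\,dx$, up to terms bounded by a multiple of
\[
\int_{\{\delta<h<2\delta\}}|J|\,\Big(\frac{|h_x\,h_{xx}|}h+\frac{|h_x|^3}{h^2}+\frac{h_x^2}h\Big)\,dx\;.
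\]
By \eqref{Classical} with $\zeta=1$ and H\"older's inequality, all integrands are integrable on $\{h>0,\;t_1<t<t_2\}$. Letting $\delta\to0$, we get
\be{Energy}
\frac12\,\Big[\int_\R\phi\,h_x^2\;dx\Big]_{t_1}^{t_2}=-\int_{t_1}^{t_2}\!\!\int_{\{h>0\}}J\,(\phi\,h_x)_{xx}\;dx\,dt\;.
\ee
In particular, $\cE$ is locally absolutely continuous and $\cE'=-\,3\,\cD$.

Since $J$ is square integrable on $[t_1,t_2]\times\R$, the equation gives $F_t=-J$. We apply the chain rule to $\int\sW_\delta(F)\,dx$, where $\sW_\delta:=\int_0^\sW c_\delta$ is smooth with compact support in $(0,M)$. We have $\int|\sW'(F)\,J|\,dx\le\sqrt{\cA\,\cD}$, which is locally integrable in time by \eqref{Abound}. Letting $\delta\to0$, we find that $\cN$ is finite, locally absolutely continuous, and that
\[
\cN'=-\int_{\{h>0\}}\sW'(F)\,J\;dx\le\sqrt{\cA\,\cD}\;.
\]

Recall that $\ell=\cE^{-1/3}$ and $\theta=3\,\eps/2$. Theorem~\ref{Thm:Ineq} shows that, for almost every $t$,
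\[
\frac{\cN'}\cN\le\frac\cD\cE\,\big(\cE\,\cN^3\big)^{-\eps/2}=\frac{\ell'}\ell\,\Big(\frac\ell\cN\Big)^\theta\,.
\]
In other words, \emph{the gap $\cN^\theta-\ell^\theta$ is nonincreasing}, and
\be{Gap}
0\le\cN^\theta-\ell^\theta\le L_0^\theta\quad\forall\,t>0\;.
\ee

The deficit $f=\cE\,\cN^3-1$ also controls the flux. With $\kappa:=\cE/\cN$, we know from \eqref{Main} that $\kappa^2\,\cA\le\cD$, so that
\be{Flux}
\hspace*{-2cm}\int_{\{h>0\}}\frac{\big|J+\kappa\,\sW'(F)\,h^n\big|^2}{h^n}\;dx=\cD-2\,\kappa\,\cN'+\kappa^2\,\cA\le2\,(\cD-\kappa\,\cN')=-\,\frac23\,\frac{\cE\,f'}{1+f}\;.
\ee
In particular $f$ is nonincreasing.

\subsection{Matching the position and the scale}

Let $x(y)$ be the generalized inverse of $F$. Fix a smooth function $\chi_0\ge0$ of $y$, even in $X$ and supported in $|X|<a/2$, such that $\int\chi_0\,dy=1$. Let $\chi_1:=X\,\chi_0/\int X^2\,\chi_0\,dy$. We define the position and the scale of the matching profile by
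\[
b:=\int_0^M\chi_0\,x(y)\;dy\quad\mbox{and}\quad\rho:=\int_0^M\chi_1\,x(y)\;dy\;.
\]
We claim that, if $f$ is smaller than a constant $f_\star\in(0,1)$, then
\be{Match}
\hspace*{-2cm}\sup_{|X|\le a/2}|\cN\,g-1|+\Big|\frac\rho\cN-1\Big|+\frac1\cN\int_0^M|x(y)-b-\rho\,X|\;dy\le C\,\sqrt f\le\frac12\;.
\ee
By scaling, we can take $\cN=1$. The quantity $g^3+3/g-4$ dominates both $(g^{3/2}-1)^2$ and $(g-1)^2/g$. Hence \eqref{Deficit} bounds $g^{3/2}-1$ by $C\sqrt f$ in $\mathrm H^1(-a/2,a/2)$, which takes care of the first term. For $\xi(y):=x(y)-X$, \eqref{Deficit} and the Cauchy-Schwarz inequality give
\[
\int_0^M\sW\;|d\xi|\le\ia{W\,\Big|\frac1g-1\Big|}+\int_{\{h=0\}}\sW(F)\;dx\le2\,\sqrt f\;.
\]
By concavity, $\min\{y,M-y\}\le C\,\sW(y)$. Therefore $\xi-\xi(M/2)$ is of order $\sqrt f$ in $\mathrm L^1(0,M)$, and also uniformly on the support of $\chi_0$. This proves \eqref{Match}.

Using $F_t=-J$ again, we have $b'=\int\chi_0(F)\,J\,dx$ and $\rho'=\int\chi_1(F)\,J\,dx$. If we replace $J$ by $-\,\kappa\,\sW'(F)\,h^n$, these integrals become $\kappa\int\chi_i\,X\,g^{n-1}\,dy$, and the error is estimated by \eqref{Flux}. As long as $f\le f_\star$, we deduce from \eqref{Match} that
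\be{ODE}
|b'|+\big|\rho'-\rho^{-n-3}\big|\le C\,\ell^{-n-3}\,\sqrt f+C\,\ell^{-\frac{n+2}2}\,\sqrt{|f'|}\;.
\ee

\subsection{Convergence to the source-type solution}

By \eqref{AN} and Jensen's inequality on $a/4<X<a/2$, we have $\cN^{1-n}\le C\,\cA$. Together with \eqref{Main} and \eqref{Gap}, this gives
\[
\ell'=\ell\,\cD/\cE\ge\cA\,\ell^{-2}\,\cN^{-2}\ge C^{-1}\,(\ell+L_0)^{-n-3}\,.
\]
Hence $R_1(t):=R(t+L_0^{n+4})\le C\,(\ell(t)+L_0)$. By \eqref{Gap}, we also have $f\le C\,(L_0/\ell)^\theta$ whenever $\ell\ge L_0$. The continuous function $\ell$ increases from a value at most $L_0$ to $+\infty$. Let $t_0$ be the time at which $\ell/L_0$ reaches a constant large enough to ensure that $f\le f_\star$. Then $\rho(t_0)+R_1(t_0)\le C\,L_0$ and, for $t\ge t_0$,
\[
R_1\le C\,\ell\quad\mbox{and}\quad\sqrt f\le C\,\sigma\quad\mbox{with}\quad\sigma:=(L_0/R_1)^{\theta/2}\,.
\]
Since $R_1'=R_1^{-n-3}$ and $\rho\mapsto\rho^{-n-3}$ is decreasing, \eqref{ODE} implies that
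\[
|b'|+\frac d{dt}\,|\rho-R_1|\le C\,\sigma\,R_1^{-n-3}+C\,R_1^{-\frac{n+2}2}\,\sqrt{|f'|}\;.
\]
On an interval on which $t+L_0^{n+4}$ doubles, the integral of the right-hand side is at most $C\,\sigma\,R_1$, by the Cauchy-Schwarz inequality and the monotonicity of $f$. These contributions grow geometrically. With $x_0:=b(t_0)$, and using $|R_1-R|\le C\,L_0$, we obtain
\[
|b-x_0|+|\rho-R|\le C\,\sigma\,R
\]
as soon as $R(t)\ge C\,L$, a condition which also guarantees that $t\ge t_0$.

Let $\tilde h:=R\,h(t,x_0+R\,\cdot)$ and $U(x):=\int_{-\infty}^x(\tilde h-H)$. The $\mathrm L^1$ distance between two distribution functions is also the $\mathrm L^1$ distance between their inverses. Thus \eqref{Match} gives $\|U\|_1\le C\,\sigma$ and $\frac32\,\|\tilde h_x\|_2^2=(1+f)\,(R/\cN)^3=1+O(\sigma)$. Since $H''$ is integrable,
\[
\|U''\|_2^2=\|\tilde h_x\|_2^2-\|H'\|_2^2+2\ia{H''\,U'}\le C\,\big(\sigma+\|U'\|_\infty\big)\;.
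\]
The Gagliardo-Nirenberg inequality $\|U'\|_\infty\le C\,\|U\|_1^{1/5}\,\|U''\|_2^{4/5}$ then yields $\|U'\|_\infty\le C\,\sigma^{1/3}$ and $\|U''\|_2\le C\,\sigma^{1/6}$. Finally, $\|U'\|_1=2\int(H-\tilde h)_+\,dx\le4\,a\,\|U'\|_\infty$. This proves \eqref{Rate} with $\gamma=\theta/12=\eps/8$.

If the initial measure is $M\,\delta_0$, then \eqref{Rate} holds for every $L>0$, with some $x_0=x_0(L)$. Taking $t=1$, we see that $x_0(L)$ stays bounded as $L\to0$. Passing to the limit along a subsequence, we find that $h$ is a translate of $h_\infty$ in space. The initial condition forces $h=h_\infty$.

\subsection{The contact lines}

Here the constants are allowed to depend on the solution. The concavity of $\sqrt H$ gives $(a-|X|)^2\le C\,H(X)$. By \eqref{Rate}, $h(t,x)$ is therefore positive if $|x-x_0|\le a\,R-C\,R^{1-\gamma/2}$.

For the outer bound we combine \eqref{Rate} with the weighted energy method of \cite{B2,HS}. Fix a large time $T$, so that the support of $h(1,\cdot)$ lies to the left of $x_T:=x_0+a\,R(T)$. For $x_1\ge x_T$, let
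\[
\mathsf I(x_1):=\int_1^T\!\!\int_{x_1}^\infty h^{n+2}\;dx\,dt\;.
\]
In \eqref{Energy}, take $t_1=1$ and $\phi=\zeta^6$ with $\zeta=\lambda\,\tanh((x-x_1)_+/\lambda)$. Apart from the dissipation term $-\,\zeta^6\,h^n\,h_{xxx}^2$, the integrand is bounded by $C\,|J|\,(\zeta^5\,|h_{xx}|+\zeta^4\,|h_x|)$. For any $\delta>0$, Young's inequality bounds this in turn by
\[
\delta\,\zeta^6\,\big(h^n\,h_{xxx}^2+h^{n-1}\,|h_{xx}|^3+h^{n-4}\,h_x^6\big)+C_\delta\,h^{n+2}\,\mathbf 1_{\{x>x_1\}}\;.
\]
We absorb the first term using \eqref{Classical} and let $\lambda\to+\infty$. This shows that $\int(x-x_1)_+^6\,h_x^2\,dx\le C\,\mathsf I(x_1)$ for $1\le t\le T$, hence $h^2\le C\,(x-x_1)^{-5}\,\mathsf I(x_1)$ for $x>x_1$. As a consequence,
\[
\mathsf I(x_2)\le C\,T\,(x_2-x_1)^{-\frac{5n+8}2}\,\mathsf I(x_1)^{1+\frac n2}\quad\forall\,x_2>x_1\ge x_T\;.
\]
By Stampacchia's lemma \cite[Lemme~4.1]{St}, such an inequality implies that $\mathsf I(x_T+\Delta)=0$ with $\Delta^{5n+8}=C\,T^2\,\mathsf I(x_T)^n$.

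Since $h_\infty(t,x-x_0)$ vanishes for $x\ge x_T$ and $t\le T$, \eqref{Rate} gives $\int_{x_T}^\infty h^{n+2}\,dx\le C\,R(t)^{-n-1-\gamma}$, and so $\mathsf I(x_T)\le C\,R(T)^{3-\gamma}$. We conclude that $\Delta\le C\,R(T)^{1-\gamma n/(5n+8)}$, where $n/(5\,n+8)\ge1/13$. The left contact line is treated in the same way, and the proof of Theorem~\ref{Thm:Main} is complete.

\section{Conclusion}

For any mobility exponent between the Hele-Shaw value and the no-slip value, a thin film forgets everything but its mass at leading order. The reason is that the length defined by its energy lags behind the length $\cN$ defined by its distribution of mass, and that the gap $\cN^\theta-\ell^\theta$ can only decrease. This relies on the three elementary properties \eqref{Three} of the profile, and requires neither a formula for $H$ nor an expansion at the contact line. The estimate \eqref{Rate} does not involve the initial energy, and its proof uses the assumptions on the support only to bound $\cN$ as $t\to0$. It therefore extends to any strong solution for which $\cN$ is initially finite. The range $0<n<1$, in which the weight in \eqref{Hardy} changes sign, and the optimal rate are beyond the present method.

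\end{document}
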